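\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rate}{rate}

\begin{document}
\title[Sharp asymptotic stability of the peakon]{Asymptotic stability of the Camassa-Holm peakon for perturbations of infinite energy, with exact rates of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
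We consider perturbations of the Camassa-Holm peakon that are small in the uniformly local space $H^1_{ul}$. We prove that the solution converges to a peakon if and only if the perturbation vanishes at $+\infty$. There is no sign condition, the energy may be infinite, and the solution may break. We then determine the rate of convergence. A tail $x^{-a}$ gives an error of order $t^{-a/2}$. A tail with exponential rate $\alpha$ gives, in the region $x>\theta t$, the exact exponent $\min\{\alpha\theta/(1+2\alpha),\,\alpha c^*/(2+2\alpha)\}$, where $c^*$ is the limiting speed. The convergence and the rates are obtained for data of any size, with a train of peakons as the limit.
\end{abstract}
\maketitle

\section{Introduction}
The Camassa-Holm equation \cite{CH} can be written as
\begin{equation}\label{CH}
u_t+uu_x+P_x=0,\qquad P=\tfrac12e^{-|\cdot|}*\bigl(u^2+\tfrac12u_x^2\bigr).
\end{equation}
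Its solitary waves are $\varphi_c(x-ct)=ce^{-|x-ct|}$, called peakons for $c>0$ and antipeakons for $c<0$. We address two questions: which perturbations of a peakon lead to convergence, and how fast?

Constantin and Strauss \cite{CS} proved that the peakon is orbitally stable in $H^1$. Molinet proved asymptotic stability when the momentum density $y=u-u_{xx}$ is a non negative finite measure \cite{M1}, and then when it is a finite measure whose negative part lies to the left of its positive part \cite{M2}. For $c=1$, the main theorem of \cite{M2} states that such data, if they satisfy $\|u_0-\varphi_1\|_{H^1}\le\eta\theta^8$, lead to convergence to a peakon in $H^1(|x|>\theta t)$. The sign condition prevents wave breaking. The proof is by compactness and gives no rate.

A second line of work uses the isospectral problem. McKean \cite{McK} conjectured that decaying solutions split into peakons, as multipeakons do \cite{BSS}. Eckhardt and Teschl \cite{ET1,ET2} proved this, with an error $o(1)$ in $L^\infty$ on sectors, when $y(t)$ is a finite measure for all times. Eckhardt \cite{E} noted that their method extends to conservative solutions with exponentially weighted energy. Eckhardt and Kostenko \cite{EK2} constructed the flow when this weight is imposed at one end only, and a class of infinite-peakon solutions is studied in \cite{CEK}. For the smooth solitons of the equation with linear dispersion, see \cite{CLLW}. Rates of convergence are classical for the KdV soliton \cite{PW}. We are not aware of sharp rates for the peakon outside the explicit solutions.

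\subsection{Statement of the results}
For $u\in H^1_{loc}(\R)$, a Radon measure $\mu\ge0$ and an open set $J$, we put
$$
[u,\mu]_J^2=\sup\Bigl\{\int_I(u^2+u_x^2)\,dx+\mu(I)\ :\ I\subset J\text{ an open interval},\ |I|\le1\Bigr\}.
$$
We write $[u]_J=[u,0]_J$ and $H^1_{ul}=\{u:[u]_\R<\infty\}$. Solutions are continued past breaking as in \cite{BC,HR}.

\begin{definition}
A \emph{conservative solution} is a family $(u(t),\mu(t))_{t\ge0}$ with the following properties. The quantity $[u(t),\mu(t)]_\R$ is locally bounded in $t$, the function $u$ is continuous, and $\nu=u_x^2\,dx+\mu$ is vaguely continuous in $t$. In the sense of distributions,
\begin{equation}\label{sys}
u_t+uu_x+P_x=0,\qquad \nu_t+(u\nu)_x=2(u^2-P)u_x,
\end{equation}
where $P=\frac12e^{-|\cdot|}*(u^2+\nu/2)$. Finally, $\mu(t)=0$ for $t=0$ and for a.e.\ $t$.
\end{definition}

For $u_0\in H^1$ there is a unique such solution of finite energy \cite{BC,BCZ}. The solutions of \cite{M1,M2} are of this type, being limits of smooth solutions in $C([0,T];H^1)$. Existence for $u_0\in H^1_{ul}$ is checked in the appendix. Our results hold for every conservative solution, so uniqueness is not needed.

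We measure the right tail of $u_0$ by
$$
\tau(x)=\sup_{a\ge x}\|u_0+u_0'\|_{L^2(a,a+1)},\qquad \alpha=\rate(\tau)\in[0,\infty],
$$
where $\rate(g)=\liminf_{s\to+\infty}s^{-1}\log(1/g(s))$. The tail $ce^{-x}$ of a peakon does not contribute to $\tau$.

\begin{hypothesis}\label{hyp}
$u_0\in H^1_{ul}$ and $\tau(x)\to0$ as $x\to+\infty$. Equivalently, $[u_0]_{(x,\infty)}\to0$.
\end{hypothesis}

We call the tail \emph{gradual} if $\supp y_0$ is unbounded above, or if $u_0$ is $C^\infty$ near $\max\supp y_0$.

\begin{theorem}\label{one}
There is a universal constant $\eta_0>0$ with the following property. Let $0<\theta<c$, let $[u_0-\varphi_c]_\R\le\eta_0\theta$, and let $(u,\mu)$ be a conservative solution with datum $u_0$. Then the following are equivalent.
\begin{itemize}
\item[(a)] Hypothesis \ref{hyp} holds.
\item[(b)] There are $c^*\ge c/2$ and a $C^1$ function $x(\cdot)$ with $\dot x\to c^*$ such that $u(t,\cdot+x(t))\to\varphi_{c^*}$ locally uniformly as $t\to+\infty$.
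\item[(c)] Assertion {\rm(b)} holds, and $[u(t)-\varphi_{c^*}(\cdot-x(t)),\mu(t)]_{(\theta t/2,\infty)}\to0$.
\end{itemize}
In this case $|c^*-c|\le C[u_0-\varphi_c]_\R$. If moreover $\theta<c^*$, then the distance $d(t)=\inf_\xi[u(t)-\varphi_{c^*}(\cdot-\xi),\mu(t)]_{(\theta t,\infty)}$ satisfies
\begin{equation}\label{rate1}
\rate(d)\ge\min\Bigl\{\frac{\theta}{2+1/\alpha},\ \frac{c^*}{2+2/\alpha}\Bigr\},
\end{equation}
with equality for every datum with a gradual tail.
\end{theorem}

For instance, every small perturbation in $C_c^\infty$ whose support meets $(0,\infty)$ gives exactly the rate $\theta/2$.

Smallness serves only to leave a single peakon in the region $x>\theta t$. For general data, let $K_0$ be the bounded self-adjoint operator on $H^1(\R)$, with scalar product $\int(f'g'+\frac14fg)$, defined by $\ip{K_0f}{g}=\frac12\int(u_0fg+u_0'(fg)')$. For $p\ge1$ and $x\ge0$ put
$$
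\tau_p(x)=\inf_{0\le R\le x}\bigl(\tau(R)+e^{-(x-R)/p}\bigr).
$$
Under Hypothesis \ref{hyp}, $\tau_p\to0$ and $\rate(\tau_p)\ge(p+1/\alpha)^{-1}$.

\begin{theorem}\label{main}
Let $u_0$ satisfy Hypothesis \ref{hyp} and let $(u,\mu)$ be a conservative solution with datum $u_0$. Assume that $\theta>\max\sigma_{ess}(K_0)$ is not an eigenvalue. Let $c_1>\dots>c_N$ be the eigenvalues of $K_0$ above $\theta$, and let $c_{N+1}\ge0$ be the maximum of the remaining spectrum. Put
$$
d(t)=\inf_{\xi\in\R^N}\Bigl[u(t)-\sum_{j=1}^N\varphi_{c_j}(\cdot-\xi_j),\ \mu(t)\Bigr]_{(\theta t,\infty)}.
$$
\begin{itemize}
\item[\bf1.] There are $C^1$ functions $x_j$ with $\dot x_j\to c_j$ such that the bracket tends to $0$ for $\xi_j=x_j(t)$.
\end{itemize}
If $N\ge1$, the following also hold.
\begin{itemize}
\item[\bf2.] For each small $\eta>0$ there is $C$ such that, for large $t$,
$$
d(t)\le C\Bigl(\tau_{2N}\bigl((\theta-\eta)t\bigr)+\tau_{2N-1}\bigl((c_N-\eta)t\bigr)^{1/2}+e^{-(\gamma_0-\eta)t}\Bigr).
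$$
Here $\gamma_0$ is the smallest of the numbers $\theta-c_{N+1}$ and $c_j-c_{j+1}$, $j<N$.
\item[\bf3.] If $0<\tau(x)\le C\tau(2x)$ for $x\ge1$, then $\sup_{s\ge t}d(s)\asymp\sqrt{\tau(t)}$ as $t\to\infty$.
\item[\bf4.] One has
\begin{equation}\label{rateN}
\rate(d)\ge\Gamma:=\min\Bigl\{\frac{\theta}{2N+1/\alpha},\ \frac{c_N}{4N-2+2/\alpha},\ \gamma_0\Bigr\},
\end{equation}
with equality for every datum with a gradual tail. If $\alpha>0$, the rate is unchanged when $[v,\mu]_{(\theta t,\infty)}$ is replaced by $(\|v\|^2_{H^1(x>\theta t)}+\mu(x>\theta t))^{1/2}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{line}
Let $u_0\in H^1_{ul}$ satisfy $[u_0]_{\{|x|>R\}}\to0$ as $R\to\infty$. Then $K_0$ is compact. To each nonzero eigenvalue $c$ corresponds a $C^1$ function $x_c$ with $\dot x_c\to c$, and
$$
\lim_{\eps\to0}\limsup_{t\to+\infty}\Bigl[u(t)-\sum_{|c|>\eps}\varphi_c(\cdot-x_c(t)),\ \mu(t)\Bigr]_\R=0 .
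$$
If $u_0\in H^1$, the same holds for the norm of $H^1(\R)$.
\end{corollary}

Peakons with $|c|<\theta$ leave the region $|x|>\theta t$. Hence the last assertion contains the convergence in $H^1(|x|>\theta t)$ obtained in \cite{M2}, for one peakon as well as for antipeakon-peakon trains.

\begin{remark}
The condition on $\theta$ in Theorem \ref{main} cannot be lowered; see Remark \ref{ess}. The linear dependence on $\theta$ in Theorem \ref{one} is optimal, as the data $\varphi_c+\varphi_{2\theta}(\cdot+L)$ show. Some condition on the tail is needed for equality in \eqref{rateN}, since $d(t)=0$ for an exact peakon. When the tail is not gradual, we prove only the inequality.
\end{remark}

The exponents have a simple interpretation. By the phase shift formulas of \cite{CH}, a peakon of small height $\delta$ is carried forward a distance close to $2\log(1/\delta)$ by each large peakon that overtakes it. Halfway through this exchange the $H^1$ error is of order $\sqrt\delta$. Waves of height $\delta$ start at $x\approx\alpha^{-1}\log(1/\delta)$. They are therefore left behind at $(2N+1/\alpha)\log(1/\delta)$, and they cross the last crest at $(2N-1+1/\alpha)\log(1/\delta)$. This accounts for the first two terms of \eqref{rateN}.

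In Section \ref{s2} we justify the Lax pair for all conservative solutions. Section \ref{s3} contains the main tool, an estimate of the decaying solution of the spectral problem that remains sharp for exponentially small eigenvalues. Section \ref{s4} follows the spectral measure in time. The results are proved in Section \ref{s5}. No inverse spectral theory is used.

\section{Conservative solutions and their Lax operator}\label{s2}
\subsection{The operator}
Let $[u,\mu]_\R<\infty$. On $\cH=H^1(\R)\times L^2(\mu)$, with elements $F=(f,\tilde f)$ and $G=(g,\tilde g)$, define
\begin{align*}
\ip FG&=\int\bigl(f'g'+\tfrac14fg\bigr)dx+\int\tilde f\tilde g\,d\mu,\\
\ip{KF}G&=\frac12\int\bigl(ufg+u_x(fg)'\bigr)dx+\frac12\int(f\tilde g+\tilde fg)\,d\mu .
\end{align*}
For $\la\ne0$ we always write $z=1/(2\la)$. The equation $KF=\la F$ means that $\tilde f=zf$ and
\begin{equation}\label{sp}
-f''+\tfrac14f=zyf+z^2f\mu .
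\end{equation}
This is the spectral problem of \cite{EK1,E}. It is a first order linear system with measure coefficients for $(f,f'-zu_xf)$. Its $H^1_{loc}$ solutions form a two-dimensional space, and their Wronskians are constant \cite[Appendix A]{E}.

The unit vector $e_x=(e^{-|\cdot-x|/2},0)$ satisfies $\ip F{e_x}=f(x)$. Let $E(\cdot)$ be the spectral resolution of $K$ and let $\sigma_x=\|E(\cdot)e_x\|^2$, a probability measure. Then
\begin{equation}\label{trace}
u(x)=\ip{Ke_x}{e_x}=\int\la\,d\sigma_x(\la).
\end{equation}
Subtracting $\varphi_c(\cdot-\xi)$ from $u$ subtracts $c\,e_\xi\otimes e_\xi$ from $K$.

For an open interval $J$, let $\cH_J$ consist of the vectors that vanish outside $J$. Let $\Pi_J$ be the projection onto $\cH_J$, and $K_J=\Pi_JK\Pi_J$. Let $Q_J$ be the projection onto $\cH_J^+=\cH_J+\operatorname{span}\{e_x:x\in\partial J\}$. This space contains $e_x$ for all $x\in\bar J$. The vector $Q_JF$ agrees with $F$ on $J$, depends only on $F|_J$, and satisfies
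$$
\|Q_JF\|^2=\int_J\bigl(f'^2+\tfrac14f^2\bigr)dx+\int_J\tilde f^2d\mu+\tfrac12\sum_{x\in\partial J}f(x)^2 .
$$
When $J=(x,\infty)$ we write the index $x$ instead of $J$; the symbol $K_0$ keeps its meaning from the introduction. Put $s_1(x)=\|K_x\|$ and $b_x=\Pi_xKe_x$. Since $\ip{KF}G$ is a local expression,
\begin{equation}\label{rankone}
KF=K_xF+\ip F{b_x}e_x\qquad(F\in\cH_x).
\end{equation}

\begin{lemma}\label{basic}
The following hold with absolute constants.
\begin{itemize}
\item[(a)] $\|K_J\|\le C\min(1,|J|)^{1/2}[u,\mu]_J$, and $K_J$ is compact if $J$ is bounded. Conversely, $[u,\mu]_I\le C\|Q_IKQ_I\|$ if $|I|=1$.
\item[(b)] $\|K_{(a,b)}-K_{(a',b)}\|\le C\|K\|\sqrt{a'-a}$ for $a<a'<b\le\infty$.
\item[(c)] $\|K_J\|\le C|J|^{1/2}\|\Pi_JKe_x\|$ if $x\in J$ and $|J|\le1$.
\item[(d)] For $r>0$,
$$\|b_x\|\le\frac{s_1(x-r)}{\sqrt{1-e^{-r}}},\qquad\|Q_xKQ_x\|\le s_1(x-r)+3\|K\|e^{-r/2}.$$
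\item[(e)] For the pair $(u_0,0)$, $C^{-1}\tau(x+1)\le s_1(x)\le C\tau(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Each term of $\ip{KF}G$ contains an undifferentiated factor $f$ or $g$. On $\cH_J$ one has $\|f\|_\infty\le|J|^{1/2}\|F\|$, and $F\mapsto f\in C(\bar J)$ is compact for bounded $J$. For long intervals, sum over unit intervals. For the converse, let $a=\|Q_IKQ_I\|$. Then $|u|\le a$ on $\bar I$ by \eqref{trace}. Test $KQ_I(1,0)$ against $(h,0)$, $h\in H_0^1(I)$, and against $(0,1_I)$. This bounds by $Ca$ both $\mu(I)^{1/2}$ and the $L^2(I)$ norm of $u_x$ minus its mean. The mean is at most $2a$ in modulus.

(b) We may assume $h=a'-a\le1$. Take unit vectors $F,G\in\cH_{(a,b)}$ with $F\perp\cH_{(a',b)}$. On $(a,a']$ we have $|f|,|g|\le\sqrt h$. On $(a',b)$ we have $\tilde f=0$ and $f''=f/4$. With $l=\min(1,b-a')$, this gives there $|f|+l|f'|\le C\sqrt h\,e^{(a'-x)/2}$, while $|g|\le\sqrt l$. Hence $|\ip{KF}G|\le C\sqrt h\,[u,\mu]_\R$, and we use (a).

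(c) For $F,G\in\cH_J$ we have $\ip{KF}G=\ip{Ke_x}H$ with $H=e^{|\cdot-x|/2}(fg,f\tilde g+\tilde fg)$, and $\|H\|\le C|J|^{1/2}\|F\|\|G\|$.

(d) The vector $\Pi_{x-r}e_x=e_x-e^{-r/2}e_{x-r}$ has norm $\sqrt{1-e^{-r}}$ and equals $(1-e^{-r})e_x$ on $(x,\infty)$. This gives the first bound. For the second, write $F\in\cH_x^+$ as $\Pi_{x-r}F+e^{-r/2}f(x)e_{x-r}$.

(e) With $w=u_0+u_0'$ we have $\ip{y_0}h=\int w(h+h')$, which gives the upper bound. The map $g\mapsto g'+g/2$ is unitary from $\cH_x$ onto $L^2(x,\infty)$. Hence $\|b_x\|^2=\frac14\int_x^\infty e^{x-s}w^2ds$, and (d) gives the lower bound.
\end{proof}

We shall also use the IMS localization formula. Suppose that $\sum\chi_k^2=1$ and $\sum\chi_k'^2\le\eps$ on $J$, and that $\chi_k$ vanishes on $J\setminus J_k$, where $J_k\subset J$. Then, on $\cH_J$,
\begin{equation}\label{IMS}
K_J=\sum_k\chi_k^*K_{J_k}\chi_k,\qquad\sum_k\|\chi_kF\|^2\le(1+4\eps)\|F\|^2 .
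\end{equation}

\begin{lemma}\label{cell}
Let $|J|=r\le3$, let $J'$ be the concentric interval of length $2r/3$, and let $I\subset J'$ be an interval with $|I|\ge r/10$. If $\la\in\mathbb C\setminus\{0\}$ and $\|K_J\|\le M|\la|$, then every solution of \eqref{sp} satisfies
$$
\sup_{J'}|f|^2+r\int_{J'}\bigl(|f'|^2dx+|zf|^2d\mu\bigr)\le\frac{C_M}r\int_I|f|^2dx .
$$
\end{lemma}
\begin{proof}
Take $\chi\in H_0^1(J)$ equal to $1$ on $J'$, of norm $O(r^{-1/2})$, and test $K(\chi,0)$ against $\cH_{J'}$. We find that $y=-q'$ on $J'$, with $r|z|^2(\int_{J'}q^2+\mu(J'))\le CM^2$. Fix $x_0\in I$ which is not an atom of $\mu$, and put
$$p=z\int_{x_0}^xq,\qquad \phi_1=e^{-p}f,\qquad \phi_2=e^p(f'-zqf).$$
Then $|p|\le CM(|x-x_0|/r)^{1/2}$ and
$$
\phi_1'=e^{-2p}\phi_2,\qquad\phi_2'=e^{2p}\bigl(\tfrac14-z^2(q^2+\mu)\bigr)\phi_1 .
$$
By Gronwall's lemma, $|\phi_1|+r|\phi_2|$ is bounded on $J'$ by $C_M$ times its value at $x_0$. The oscillation of $r\phi_2$ on $I$ is at most $C_M\sup_I|f|$. Integrating the first equation over a subinterval of $I$ of length $r/C_M$ on which $|p|\le1/10$, we get $r|\phi_2(x_0)|\le C_M\sup_I|f|$. This proves the estimate with $C_M\sup_I|f|^2$ on the right. The Gagliardo-Nirenberg inequality on $I$ concludes.
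\end{proof}

\subsection{The time evolution}
\begin{proposition}\label{lax}
Let $(u,\mu)$ be a conservative solution and $T>0$. There are continuous functions $f_1,f_2$ on $[0,T]\times\R$, with first derivatives in $L^\infty_tL^2_{loc}$, analytic in $\la\ne0$ and real for real $\la$, with the following properties. For each $t$ they solve \eqref{sp} and $f_1f_2'-f_1'f_2=1$. Both satisfy
\begin{equation}\label{time}
f_t+(u+\la)f_x=\tfrac12u_xf .
\end{equation}
A linear combination of them that is in $H^1$ near $+\infty$ (or $-\infty$) at one time is so at all times.
\end{proposition}
\begin{proof}
Put
$$
\mathsf A=\begin{pmatrix}zu_x&1\\ \frac14-zu-z^2\nu&-zu_x\end{pmatrix},\qquad
\mathsf B=\begin{pmatrix}0&-\la\\ -\frac\la4+\frac u2+z(P-u^2)&0\end{pmatrix},
$$
and $\mathsf V=\mathsf B-u\mathsf A$. For $\Phi=(f,f_x-zu_xf)^T$, equation \eqref{sp} is $\Phi_x=\mathsf A\Phi$, and \eqref{time} is the first row of $\Phi_t=\mathsf V\Phi$. Using $P-P_{xx}=u^2+\nu/2$, one checks entry by entry that \eqref{sys} gives $\mathsf A_t-\mathsf V_x+[\mathsf A,\mathsf B]=0$.

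Denote mollification in $x$ by an exponent $\eps$. Then
$$
\Omega^\eps:=\mathsf A^\eps_t-\mathsf V^\eps_x+[\mathsf A^\eps,\mathsf V^\eps]
=\bigl([\mathsf A^\eps,\mathsf B^\eps]-[\mathsf A,\mathsf B]^\eps\bigr)-[\mathsf A^\eps,(u\mathsf A)^\eps-u\mathsf A^\eps].
$$
The first difference tends to $0$ in $L^1_{loc}(dx)$ because $\mathsf B$ is continuous. The last commutator contains no product of two factors $\nu$. It is therefore bounded by
$$
C\Bigl(\int_{x-\eps}^{x+\eps}|u_x|\Bigr)(1+|u_x|)^\eps|\mathsf A|^\eps\le C\Bigl(\sqrt\eps+\int_{x-\eps}^{x+\eps}u_x^2\Bigr)|\mathsf A|^\eps .
$$
Thus $\Omega^\eps(t)\to0$ in $L^1_{loc}$ for each $t$, boundedly in $t$.

By Fubini's theorem we can choose $x_\eps\in[0,1]$ with $\int_0^T\nu^\eps(t,x_\eps)dt\le C$. Define a matrix $\Phi^\eps$ by $\Phi^\eps(0,x_\eps)=\mathrm{Id}$, by $\Phi^\eps_t=\mathsf V^\eps\Phi^\eps$ on $x=x_\eps$, and by $\Phi^\eps_x=\mathsf A^\eps\Phi^\eps$ everywhere. It has determinant $1$ and is locally bounded in $(t,x,\la)$, uniformly in $\eps$. The defect $D=\Phi^\eps_t-\mathsf V^\eps\Phi^\eps$ vanishes at $x_\eps$ and solves $D_x=\mathsf A^\eps D+\Omega^\eps\Phi^\eps$. So it tends to $0$ pointwise and locally boundedly.

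The derivatives of $\Phi^\eps$ are thus bounded in $L^\infty_tL^1_{loc}$, and those of its first row in $L^\infty_tL^2_{loc}$. By the theorems of Ascoli and Montel, a subsequence converges in $C_tL^2_{loc}$ for all $\la\neq0$, and its first row converges locally uniformly. This suffices to pass to the limit in $\Phi^\eps_x=\mathsf A^\eps\Phi^\eps$ and in the first row of the time equation. We take for $(f_1,f_2)$ the first row of the limit.

Finally, \eqref{time} and Lemma \ref{cell} give $|\frac d{dt}\int_I|f|^2|\le C\|f\|^2_{H^1(I)}\le C\int_I|f|^2$, uniformly over unit intervals $I$. The last assertion follows.
\end{proof}

Let $\la\ne0$ be real. The angle $\vartheta=\arg(f_1+if_2)$ satisfies $\vartheta_x=(f_1^2+f_2^2)^{-1}$ and $\vartheta_t=-(u+\la)\vartheta_x$. So it is $C^1$, and its level curves are the unique solutions of $\dot x=u(t,x)+\la$. Call a bounded interval $J$ a \emph{$\la$-interval} if $\la$ is an eigenvalue of $K_J$. This means that $\vartheta$ increases by a multiple of $\pi$ across $J$. As for smooth solutions, it follows that
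\begin{equation}\label{flow}
\text{the flow of $u+\la$ maps $\la$-intervals to $\la$-intervals, in both time directions.}
\end{equation}
Now $\|K_J\|$ is the supremum of $|\la|$ over the $\la$-intervals contained in $J$. Hence $\|K(t)\|$ is constant, and Lemma \ref{basic}(a) gives
\begin{equation}\label{apriori}
\sup_t\,[u(t),\mu(t)]_\R\le C[u_0]_\R .
\end{equation}
The idea of bounding local norms by the spectral radius is taken from \cite{EK2}.

By the scaling $u\mapsto au(at,x)$, \emph{we assume from now on that $\|K\|\le1$}. Then $|u+\la|\le2$ in \eqref{flow}, so
\begin{equation}\label{speed}
s_1(t,x+2|t-t'|)\le s_1(t',x).
\end{equation}

\begin{remark}\label{compact}
By Ascoli's theorem, a sequence of solutions that is uniformly bounded for $[\cdot]_\R$ has a subsequence along which $u$ and $P$ converge locally uniformly and $\nu(t)$ converges vaguely for each $t$. The limit has all the properties of a conservative solution, except possibly the vanishing of $\mu$.
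\end{remark}

\section{Estimates at a fixed time}\label{s3}
In this section $\|K\|\le1$ and $s_1(x)\to0$ as $x\to+\infty$. Each $K_x$ is compact, since it differs from $K_{(x,x')}\oplus K_{x'}$ by an operator of finite rank. Let $\la_i(x)$ be its eigenvalues, ordered by decreasing modulus and completed by zeros. Put
$$
s_i(x)=|\la_i(x)|,\qquad X_i(\delta)=\inf\{x:s_i(x)\le\delta\}\in[-\infty,\infty).
$$
The functions $s_i$ are non increasing, and $\frac12$-H\"older by Lemma \ref{basic}(b).

If $s_{n+1}(X)\le\delta$, then
\begin{equation}\label{cut}
\|K_J\|\le\delta\quad\text{for each interval $J\subset(X,\infty)$ avoiding }X_1(\delta),\dots,X_n(\delta).
\end{equation}
Indeed, let $J=(a,b)$ and let $i\le n$ be minimal with $s_{i+1}(a)\le\delta$. The case $i=0$ is clear. Otherwise $X_i(\delta)\ge b$, so $s_i(b')>\delta$ for $a<b'<b$. As $K_{(a,b')}\oplus K_{b'}$ is a compression of $K_a$, we get $\|K_{(a,b')}\|\le\delta$.

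Fix a point $Y$. For $|\la|>s_1(Y)$, the $H^1$ solutions of \eqref{sp} on $(Y,\infty)$ are given by the multiples of
\begin{equation}\label{psi}
e_Y+(\la-K_Y)^{-1}b_Y .
\end{equation}
Let $\psi_\la$ be this solution, continued to $\R$, and let $\Psi_\la=(\psi_\la,z\psi_\la)$. It satisfies $\psi_\la(Y)=1$, is analytic in the disc $2|z|s_1(Y)<1$, and equals $e^{(Y-x)/2}$ at $z=0$. The next lemma is a form of the scalar eigenfunction expansion of singular Weyl theory; compare \cite{GZ}.

\begin{lemma}\label{expand}
For $X\le Y$, $F\in\cH_X^+$ and Borel sets $S\subset\{|\la|>s_1(Y)\}$,
$$
\|E(S)F\|^2=\int_S\ip F{Q_X\Psi_\la}^2d\sigma_Y(\la).
$$
In particular $d\sigma_x=\psi_\la(x)^2d\sigma_Y$ on $\{|\la|>s_1(Y)\}$. In this set the spectrum of $K$ is simple and coincides with the support of $\sigma_Y$.
\end{lemma}
\begin{proof}
By \eqref{rankone}, $K-\la:\cH_X\to\cH_X^+$ is Fredholm of index $-1$. The orthogonal complement of its range is spanned by $Q_X\Psi_\la$. So it is injective, and bounded below locally uniformly in $\la$. With $\hat F(\la)=\ip F{Q_X\Psi_\la}$, we obtain $F-\hat F(\la)e_Y=(K-\la)G_\la$, where $G_\la$ is locally bounded.

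Cut a compact interval into $p$ equal parts $\Delta$ and pick $\la_\Delta\in\Delta$. Then $\|E(\Delta)(F-\hat F(\la_\Delta)e_Y)\|^2=O(p^{-2})$. Summing and letting $p\to\infty$ gives $E(S)F=\hat F(K)E(S)e_Y$. The last assertion follows because $\bigcup_X\cH_X^+$ is dense.
\end{proof}

We shall iterate Lemma \ref{cell} along \emph{chains}. Given $x_0$ and a $1$-Lipschitz function $\ell$ with $0<\inf\ell\le\ell\le1$, put $x_{m+1}=x_m+\ell(x_m)/8$ and $I_m=(x_m,x_{m+1})$. Let $J_m$ be the interval with center $x_m$ and length $\ell(x_m)$. For solutions of \eqref{sp},
\begin{equation}\label{chain}
\|K_{J_m}\|\le M|\la|\quad\Longrightarrow\quad\sup_{I_m}|f|\le C_M\sup_{I_{m+1}}|f| .
\end{equation}
An interval $[a,b]$ contains at most $1+9\int_a^bdx/\ell$ points $x_m$, and the $J_m$ have bounded overlap.

\begin{lemma}\label{product}
Let $n\ge0$, $0<\delta\le1/2$ and $x\le Y$. Assume $s_{n+1}(x)\le\delta$ and $s_1(Y)\le\delta$. Then, for complex $\la$ with $|\la|\ge C_n\delta$,
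$$
|\psi_\la(x)|=\prod_{i\le n}\Bigl|1-\frac{\la_i(x)}\la\Bigr|\,\exp\Bigl(\frac{Y-x}2+O_n\Bigl(\frac\delta{|\la|}\bigl(Y-x+\log\tfrac1\delta\bigr)\Bigr)\Bigr).
$$
\end{lemma}
\begin{proof}
Let $L=Y-x+\log(1/\delta)$. Use the chain starting at $x$ with
$$\ell=\min\bigl(1,\ \delta^2+\operatorname{dist}(\cdot,\{x,X_1(\delta),\dots,X_n(\delta)\})\bigr).$$
Each $J_m$ either avoids these points or has length at most $2\delta^2$. In both cases $\|K_{J_m}\|\le C\delta$, by \eqref{cut} or Lemma \ref{basic}(a). For $|\la|\ge2\delta$, \eqref{psi} gives $|\psi_\la|\le1+1/\delta$ on $[Y,\infty)$. So \eqref{chain} gives $|\psi_\la(x)|\le e^{C_nL}$.

In $\{|\la|>\delta\}$, the zeros of $\psi_\la(x)$ are the eigenvalues of $K_x$. They are simple, because $1/\psi_\la(x)=\ip{e_x+(\la-K_x)^{-1}b_x}{e_Y}$. Therefore
$$
D(z)=e^{(x-Y)/2}\,\psi_\la(x)\prod_{i\le n}\bigl(1-2z\la_i(x)\bigr)^{-1}
$$
is analytic without zeros for $|z|<1/(2\delta)$, and $D(0)=1$. On one of the circles $|\la|=2\cdot4^k\delta$, $0\le k\le n$, all the factors $|1-2z\la_i(x)|$ are at least $1/2$. On this circle $\log|D|\le C_nL$. The Borel-Carath\'eodory inequality now gives $|\log D(z)|\le C_n|z|\delta L$ for $|\la|\ge4^{n+1}\delta$.
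\end{proof}

This formula loses its precision when $|\la|$ is comparable to $\delta$. The next result reaches that range by a suitable choice of scale.

\begin{proposition}\label{static}
Let $n\ge0$ and $\eta>0$. For every sufficiently small $\kappa=\kappa(n,\eta)>0$ and every $A\ge1$, there is $C$ with the following property. Assume $0<\delta\le1/2$, $\delta^2\le r\le1$, $X\le Y$, $L\ge Y-X+\log(1/\delta)$ and
\begin{equation}\label{hstatic}
s_{n+1}(X)\le\delta,\qquad\|K_{(X-2r,X+2r)}\|\le A\delta .
\end{equation}
Assume also $s_1(Y)\le\kappa^2\delta$. Then there is $\delta'\in[\kappa\delta,\delta/2]$ such that, with $X'=\max(X,X_{n+1}(\delta'))$,
$$
\psi_\la(x)^2+\min(1,x-X+r)\|Q_x\Psi_\la\|^2\le Ce^{\eta L}|\la|^{-2n}e^{Y-x}
$$
for $X'\le x\le Y$ and all real $\la$ with $\delta'/10\le|\la|\le1$.
\end{proposition}
For $r=\delta^2$, the second condition in \eqref{hstatic} holds with an absolute constant $A$.
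\begin{proof}
Put $d_0(x)=\min(1,r+|x-X|)$ and $d_i(x)=\min(1,\delta^2+|x-X_i(\delta)|)$ for $1\le i\le n$. Let $\ell=\min_{0\le i\le n}d_i$. Then $\int_X^{Y+2}dx/\ell\le C_nL$. As above, $\|K_{J_m}\|\le CA\delta$ along every chain starting in $[X,\infty)$. H\"older continuity gives $s_i\le C\sqrt{d_i}$ for $1\le i\le n$.

\emph{Step 1. Choice of the scale.} Let $\eps$ be small and let $p$ be a large integer, both depending on $n$ and $\eta$ only. Take $\kappa\le\eps^{p+1}$. The points $Z_k=\max(X,X_{n+1}(\eps^k\delta))$, $k\le p+1$, are non decreasing and lie in $[X,Y]$. So there is $1\le k\le p$ with
$$\int_{Z_k}^{Z_{k+1}}\frac{dx}\ell\le\frac{C_nL}p .$$
We set $\delta'=\eps^k\delta$, so that $X'=Z_k$.

\emph{Step 2. The pointwise bound.} Let $w=\prod_{i=1}^n\max(d_i,\la^2)$. Let $h(x)=e^{Y-x}$ for $x\le Y$ and $h(x)=e^{(Y-x)/2}$ for $x\ge Y$. We claim that
\begin{equation}\label{pointwise}
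\psi_\la(x)^2\le Ce^{C_n(\eps+1/p)L}|\la|^{-2n}w(x)h(x)\qquad(x\ge X').
\end{equation}
On $[Z_{k+1},Y]$ this follows from Lemma \ref{product} at the scale $\eps\delta'\le10\eps|\la|$, and from $s_i\le C\sqrt{d_i}$. For $x>Y$, apply the same lemma with $n=0$ between $Y$ and $x$.

The chain starting at $Z_k$ passes $Z_{k+1}$ after at most $1+C_nL/p$ steps. If $J_m$ avoids $X'$ and the points $X_i(\delta')$, $i\le n$, then $\|K_{J_m}\|\le\delta'\le10|\la|$. In that case \eqref{chain} holds with an absolute constant. There are at most $C_n$ other steps, each with a constant depending on $A/\kappa$. Finally $h$ decreases, and $w$ changes by at most a factor $C_n$ at each step. This proves \eqref{pointwise}. We fix $\eps$ and $p$ so that $C_n(\eps+1/p)\le\eta/2$.

\emph{Step 3. The norm.} Use the chain for $\ell_\la=\max(\ell,\la^2)$ starting at $x$. Along it $\|K_{J_m}\|\le C|\la|$, so Lemma \ref{cell} gives $\|Q_x\Psi_\la\|^2\le C\int_x^\infty\psi_\la^2\ell_\la^{-2}$. Since $\ell_\la\ge d_0w$, we have
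$$
\int_x^\infty\frac{wh}{\ell_\la^2}\le\frac1{d_0(x)}\int_x^\infty\frac h\ell\le\frac{CLe^{Y-x}}{d_0(x)} .
$$
Together with \eqref{pointwise} this concludes the proof.
\end{proof}

The last lemma will show that a small eigenvalue of $K_X$ which is not explained by nearby spectrum of $K$ can occur only at a crest.

\begin{lemma}\label{dich}
Let $0<16\delta\le\rho\le1$ and $E_1=E(\{\delta/10\le|\la|<\rho\})$. Assume $\|E_1\Pi_X\|\le1/10$.
\begin{itemize}
\item[(a)] If $K_X$ has an eigenvalue of modulus $\delta$, then $\sigma_X((-\rho,\rho))\le C(\delta/\rho+\|E_1e_X\|^2)$.
\item[(b)] If $\|b_X\|\le\rho/20$, then $K_X$ has at most one eigenvalue with modulus in $[\delta,\rho/2]$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $E_0=E(\{|\la|<\delta/10\})$ and $E_2=E(\{|\la|\ge\rho\})$. Let $K_XF=\la_0F$, with $\|F\|=1$ and $\delta\le|\la_0|\le\rho/2$. By \eqref{rankone}, $(K-\la_0)F=\beta e_X$ with $|\beta|\le\|b_X\|$. Hence $E_iF=\beta(K-\la_0)^{-1}E_ie_X$ for $i=0,2$, which gives
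\begin{equation}\label{angle}
\|E_2F\|\le2|\beta|/\rho,\qquad|\ip F{E_0e_X}|\ge\tfrac9{11}\|E_0F\|\,\|E_0e_X\| .
\end{equation}

(a) Take $|\la_0|=\delta$. If $\beta^2\ge\delta\rho$, then $\|E_0e_X\|\le2\delta/|\beta|\le2\sqrt{\delta/\rho}$. Otherwise $\|E_2F\|\le2\sqrt{\delta/\rho}\le1/2$, so $\|E_0F\|\ge1/2$. Since $F\perp e_X$, \eqref{angle} then gives $\|E_0e_X\|\le C(\|E_1e_X\|+\|E_2F\|)$.

(b) Here $\|E_0F\|^2\ge0.98$. So $E_0e_X\ne0$ and $|\ip F{E_0e_X}|\ge0.8\|E_0e_X\|$. By Bessel's inequality, two orthonormal vectors cannot both have this property.
\end{proof}

\section{Properties of the spectral measure for large times}\label{s4}
We now consider a solution whose datum satisfies Hypothesis \ref{hyp}. By Lemma \ref{basic}(e) and \eqref{speed}, Section \ref{s3} applies at every time. Quantities without a time argument are taken at time $t$. The following lemma replaces the classical evolution law of the norming constants, which need not be defined for our data.

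\begin{lemma}\label{evol}
Let $\eps>0$ be below an absolute constant. Let $0<\delta\le1$, $s_1(0,R)\le\eps\delta$ and $Y\ge R+3t+1$. Then $s_1(t,Y)\le\eps\delta$ and, on $\{|\la|\ge\delta\}$,
$$
e^Yd\sigma_{t,Y}(\la)=\exp\Bigl(R+\la t+O\bigl(1+\eps(Y-R+\log\tfrac1\delta)\bigr)\Bigr)d\sigma_{0,R}(\la).
$$
\end{lemma}
\begin{proof}
By \eqref{speed}, $s_1(s,Y-t-1)\le\eps\delta$ for $0\le s\le t$. For $|\la|>\eps\delta$, let $f$ and $\phi$ be the combinations of $f_1,f_2$ determined by $f(0,\cdot)=\psi_\la(0,\cdot)$, $\phi(0,Y)=0$ and $f\phi'-f'\phi=1$.

For non real $\la$, let $f_-$ be the combination which is in $H^1$ near $-\infty$ and satisfies $ff_-'-f'f_-=1$. By Proposition \ref{lax}, $f$ and $f_-$ form the Green function of \eqref{sp} at every time. Thus
$$
g(s):=\int\frac{\la\,d\sigma_{s,Y}(c)}{\la-c}=f_-(s,Y)f(s,Y).
$$
Since $f_-=\phi+g(0)f$, we have $g(t)=g(0)f(t,Y)^2+\phi(t,Y)f(t,Y)$. Both $f$ and $\phi$ are analytic across the real axis and real on it. The Stieltjes inversion formula therefore gives
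$$d\sigma_{t,Y}=f(t,Y)^2d\sigma_{0,Y}\quad\text{on }\{|\la|>\eps\delta\}.$$

Now let $\la$ be real with $\delta\le|\la|\le1$, and let $s\le t$. By \eqref{psi} and Lemma \ref{basic}(d),
$$f(s,\cdot)/f(s,Y)=e^{(Y-\cdot)/2}+O(\eps)\quad\text{in }H^1(Y,Y+1),$$
and $|u(s)|\le\eps+3e^{-t/2}$ on $[Y,Y+1]$. So \eqref{time} gives
$$\frac d{ds}\int_Y^{Y+1}\log f\,dx=\frac\la2+O(\eps+e^{-t/2}).$$
Hence $f(t,Y)^2=e^{\la t+O(1+\eps t)}$. It remains to compare $\sigma_{0,Y}$ with $\sigma_{0,R}$, using Lemma \ref{expand} and Lemma \ref{product} with $n=0$.
\end{proof}

By Lemmas \ref{expand} and \ref{evol}, the nonzero spectrum and the nonzero eigenvalues of $K(t)$ do not depend on $t$. Also $0\in\sigma_{ess}(K)$, because $\|K\Pi_x\|\le s_1(x)+\|b_x\|\to0$.

Unless otherwise stated, we now take $Y=5t$. Combine Proposition \ref{static} with $L=6t$, Lemma \ref{expand}, and Lemma \ref{evol} with $\eps=10\kappa$. This gives the following statement.

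\begin{lemma}\label{step}
Given $n$ and $\eta$, the following holds for every small $\kappa$, every $A$, and all $t\ge t_0(n,\eta,\kappa,A)$. Let $e^{-t}\le\delta\le1/2$, $\delta^2\le r\le1$ and $0\le X\le3t$ satisfy \eqref{hstatic} at time $t$. Assume $s_1(0,R)\le\kappa^2\delta$ for some $R\in[0,t]$. Then there is $\delta'\in[\kappa\delta,\delta/2]$ such that $X'=\max(X,X_{n+1}(\delta'))\le3t$ and
\begin{equation}\label{stepest}
\|K^nE(S)e_x\|^2+\min(1,x-X+r)\|K^nE(S)Q_x\|^2\le e^{R-x+t\sup S+\eta t/4}
\end{equation}
for $X'\le x\le Y$ and all Borel sets $S\subset\{|\la|\ge\delta'/10\}$.
\end{lemma}

We use the notation of Theorem \ref{main}. We may assume $\theta\le2$.

\begin{proposition}\label{fixed}
Fix $0<\rho<\min(\theta,1/2)$ and $R\ge0$ with $s_1(0,R)\le\rho/2$. Put $S_j=\{\la\le c_j,\ |\la|\ge\rho\}$. As $t\to\infty$, the following hold.
\begin{itemize}
\item[(a)] $X_j(\rho)=c_jt+o(t)$ for $j\le N$, and $X_{N+1}(\rho)\le c_{N+1}t+o(t)$. If $\theta\le\vartheta<c_j$, then $K_{\vartheta t}$ has eigenvalues $c_i+o(1)$ for all $i\le j$.
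\item[(b)] Uniformly for $\theta t-2\le x\le Y$ and $|\la|\ge\rho$,
\begin{equation}\label{weights}
d\sigma_{t,x}(\la)=\prod_{i\le N}\Bigl(1-\frac{\la_i(x)}\la\Bigr)^2e^{\la t-x+o(t)}\,d\sigma_{0,R}(\la).
\end{equation}
\item[(c)] Uniformly for $\theta t-2\le x\le4t$, with $I=(x,x+1)$, $i\le N$ and $j\le N+1$,
$$
\|E(\{c_i\})Q_I\|^2\le e^{-|x-c_it|+o(t)},\qquad\|E(S_j)Q_x\|^2\le e^{c_jt-x+o(t)} .
$$
\end{itemize}
\end{proposition}
\begin{proof}
Suppose that $j\le N+1$ and $X=X_j(\rho)\ge(c_j+\eta)t$ for arbitrarily large $t$. Apply Lemma \ref{step} with $n=j-1$, $\delta=\rho$, $r=\rho^2$ and a suitable fixed value of $R$. Then $X'=X_j(\delta')$, and $\|E(S)Q_{X'}\|\to0$ for $S=\{\la\le c_j,\ |\la|\ge\delta'/10\}$. So $K_{X'}$ is within $\delta'/10+o(1)$ of an operator of rank at most $j-1$. This contradicts $s_j(X')=\delta'$. The upper bounds in (a) follow.

As $\rho$ is arbitrary, $s_{N+1}(\theta t-2)\to0$. Lemmas \ref{expand}, \ref{product} and \ref{evol} now give \eqref{weights} with an error $O(\eps t)+O_\eps(1)$, for every $\eps>0$. Indeed, replacing $R$ by a larger fixed point changes $\sigma_{0,R}$ on $\{|\la|\ge\rho\}$ by a factor bounded above and below. This proves (b).

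We have $\sigma_{0,R}(\{c_i\})>0$ and $\sigma_{t,\vartheta t}(\{c_i\})\le1$. If $c_i>\vartheta$, the product in \eqref{weights} must therefore tend to $0$ at $\la=c_i$, $x=\vartheta t$. This completes (a).

For (c), note that Lemmas \ref{expand} and \ref{cell} give, for $S\subset\{|\la|\ge\rho\}$,
$$
\|E(S)Q_I\|^2\le C\int_I\sigma_s(S)\,ds,\qquad\|E(S)Q_x\|^2\le C\int_x^Y\sigma_s(S)\,ds+C\sigma_Y(S).
$$
In view of \eqref{weights}, it only remains to show that $\sigma_x(\{c_i\})\le e^{x-c_it+o(t)}$. Among $N+1$ fixed small circles around $c_i$, one stays away from all the $\la_k(x)$, $k\le N$. On this circle, Lemma \ref{product} gives
$$
|\ip{(\la-K)^{-1}e_x}{e_Y}|=\frac{|\ip{(\la-K)^{-1}e_x}{e_x}|}{|\psi_\la(x)|}\le e^{(x-Y)/2+o(t)} .
$$
Taking the residue at $c_i$, we get $\sigma_x(\{c_i\})\sigma_Y(\{c_i\})\le e^{x-Y+o(t)}$. Finally $\sigma_Y(\{c_i\})=e^{c_it-Y+o(t)}$ by \eqref{weights}.
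\end{proof}

\begin{remark}\label{ess}
If $0<\theta<\max\sigma_{ess}(K_0)$, then $u(t)$ cannot approach the sums of $n$ peakons on $(\theta t,\infty)$, for any $n$. Otherwise $s_{n+1}(\theta t)\to0$, and the proof above gives \eqref{weights} at $x=\theta t$ with $n$ factors. Among $n+1$ fixed points of the spectrum above $\theta$, one stays away from the $\la_i(\theta t)$. A small neighborhood of it would have $\sigma_{t,\theta t}$-measure larger than $1$.
\end{remark}

\section{Asymptotic stability results}\label{s5}
\subsection{Convergence to a train of peakons}\label{upper}
If $N=0$, Proposition \ref{fixed}(c) gives $\|Q_{\theta t}KQ_{\theta t}\|\le\rho+o(1)$ for all small $\rho$, and Lemma \ref{basic}(a) proves part {\bf1}.

Let $N\ge1$ and $\gamma=\min_{j\le N}(c_j-c_{j+1})\ge\gamma_0$. Fix $0<\eta<\min(\gamma,\theta,c_N-\theta)$ and put
$$
\rho=\eta/4,\qquad\omega=e^{-(\gamma-\eta)t},\qquad m(x)=\sigma_x((-\rho,\rho)).
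$$
Let $F_j$ be a unit eigenvector of $K(t)$ for $c_j$, and let $E_j'=E(\{|\la|\ge\rho\}\setminus\{c_j\})$. We take $\kappa$ as in Lemma \ref{step} for all $n\le N$, and $t$ is always large. By Proposition \ref{fixed}(c),
\begin{equation}\label{omega}
\|E_j'Q_I\|^2\le\omega\quad\text{for unit intervals $I$ meeting }\{|x-c_jt|\le\eta t/4\}.
\end{equation}

\begin{lemma}\label{crest}
There are $\delta_0>0$ and $C_1$, depending on $\eta$, such that the following holds for large $t$. Let $\delta\le\delta_0$, $j\le N+1$ and $X=X_j(\delta)\in[\theta t-2,3t]$. With $E_1$ as in Lemma \ref{dich}, assume $\|E_1Q_X\|\le1/10$ and $\|E_1e_X\|^2\le\delta_0$. Then
$$j\le N,\qquad|X-c_jt|\le\eta t/4,\qquad m(X)\le C_1(\delta+\|E_1e_X\|^2).$$
\end{lemma}
\begin{proof}
The bound on $m(X)$ is Lemma \ref{dich}(a). We choose $\delta_0$ so that it implies $m(X)\le(\rho/100)^2$. Since $\sigma_X$ has mass $1$, Proposition \ref{fixed}(c) forces $|X-c_it|\le\eta t/4$ for some $i\le N$. By \eqref{omega}, $\sigma_X(\R\setminus\{c_i\})\le m(X)+\omega$. Hence
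$$
\|b_X\|\le\|(K-c_i)e_X\|\le\rho/20,\qquad\|\Pi_XF_i\|^2\le m(X)+\omega .
$$
Proposition \ref{fixed}(c), with $\rho/4$ in place of $\rho$, also gives
$$\|\Pi_XKE(\{\la\le c_{i+1}\})\Pi_X\|\le\rho/4+o(1).$$
So $s_i(X)\le\rho/2$. As $s_j(X)=\delta$, Lemma \ref{dich}(b) excludes $j>i$. The case $j<i$ is excluded by $X\ge X_j(\rho)=c_jt+o(t)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, part 2.}

\emph{Step 1. The small part of the spectrum.} Let $\delta_*=C_2\tau_{2N}((\theta-\eta)t)$. If $C_2$ is large, there is $R\ge0$ with
$$
s_1(0,R)\le\kappa^2\delta_*,\qquad R+2N\log(1/\delta_*)\le(\theta-\eta)t .
$$
In particular $R\le t$ and $\delta_*\ge e^{-t}$.

Suppose that $\delta_*\le\delta\le\delta_0$, $X\in[\theta t-2,\theta t-1]$ and $s_{N+1}(X)\le\delta$. Apply Lemma \ref{step} with $n=N$, $r=\delta^2$ and $S=\{\delta'/10\le|\la|<\rho\}$. The right side of \eqref{stepest} is at most $C\delta_*^{2N}e^{-\eta t/2}$. We claim that $X'\le X+t^{-2}$. Otherwise $X'=X_{N+1}(\delta')$ and $\|E(S)Q_{X'}\|^2\le Ct^2e^{-\eta t/2}$, which contradicts Lemma \ref{crest}.

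By Proposition \ref{fixed}(a) we may start from $(\delta,X)=(\delta_0,\theta t-2)$. We iterate the map $(\delta,X)\mapsto(\delta',X')$. After at most $2t$ steps we obtain
\begin{equation}\label{flat}
s_{N+1}(\theta t-1)\le\delta_* .
\end{equation}
Apply the argument once more, to $(\delta_*,\theta t-1)$, and use \eqref{stepest} at $x=\theta t$. Since $|\la|\le C\delta_*^{1-2N}\la^{2N}$ on $S$, we get
\begin{equation}\label{small}
\|Q_{\theta t}KE((-\rho,\rho))Q_{\theta t}\|\le\delta_* .
\end{equation}

\emph{Step 2. The crests.} Let $\delta_\sharp=C_2\tau_{2N-1}((c_N-\eta)t)+\omega^2$. There is now $R\ge0$ with
$$
s_1(0,R)\le\kappa^2\delta_\sharp,\qquad R+(2N-1)\log(1/\delta_\sharp)\le(c_N-\eta)t .
$$
Fix $j\le N$. Call $\delta\le\delta_0$ \emph{good} if $X=X_j(\delta)$ satisfies $|X-c_jt|\le\eta t/4$ and $m(X)\le2C_1\delta$.

Let $\delta\ge\delta_\sharp$ be good and let $J=(X-2\delta,X+2\delta)$. By \eqref{omega},
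$$\|\Pi_J(K-c_j)e_X\|\le2\sqrt{m(X)}+2\omega\le C\sqrt\delta .$$
Apply Lemma \ref{basic}(c) to the pair $(u-\varphi_{c_j}(\cdot-X),\mu)$, whose operator maps $e_X$ to $(K-c_j)e_X$. As $\|\Pi_Je_X\|^2\le4\delta$, this gives $\|K_J\|\le A\delta$, with $A$ independent of $t$ and $\delta$.

We can therefore use Lemma \ref{step} with $n=j-1$ and $r=\delta$. For $S$ as in Step 1 and $X'=X_j(\delta')$, it gives
$$
\|E(S)e_{X'}\|^2+r\|E(S)Q_{X'}\|^2\le C\delta^{2-2j}e^{R-c_jt+3\eta t/4}\le C\delta e^{-\eta t/4}.
$$
By Lemma \ref{crest}, $\delta'$ is good. The same computation with $\delta=\delta_0$ and $r=\delta_0^2$ produces a first good scale, since $X_j(\delta_0)=c_jt+o(t)$. By iteration there is a good scale below $\delta_\sharp$. We thus obtain a point $\xi_j$ with
$$
|\xi_j-c_jt|\le\eta t/4,\qquad m(\xi_j)\le C\delta_\sharp .
$$

\emph{Step 3. Conclusion.} The operator of the pair $(u-\sum_j\varphi_{c_j}(\cdot-\xi_j),\mu)$ is
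\begin{equation}\label{decomp}
KE((-\rho,\rho))+KE(S_{N+1})+\sum_{j\le N}c_j\bigl(F_j\otimes F_j-e_{\xi_j}\otimes e_{\xi_j}\bigr).
\end{equation}
Let $I\subset(\theta t,\infty)$ be a unit interval. After compression by $Q_I$, the first term has norm at most $\delta_*$ by \eqref{small}. The second has norm at most $e^{(c_{N+1}-\theta)t+o(t)}$ by Proposition \ref{fixed}(c).

For the third, choose the sign of $F_j$ so that $a_j=\ip{F_j}{e_{\xi_j}}\ge0$. Then $1-a_j\le m(\xi_j)+\omega$, and
$$
G_j:=F_j-e_{\xi_j}=(1-a_j)F_j-E((-\rho,\rho))e_{\xi_j}-E_j'e_{\xi_j}.
$$
Hence
\begin{equation}\label{Gj}
\|G_j\|^2=2(1-a_j)\le C\sqrt{\delta_\sharp},\qquad\|Q_IG_j\|\le C\sqrt{\delta_\sharp}+\sqrt\omega\,\|Q_IE_j'\| .
\end{equation}
Moreover $\|Q_Ie_{\xi_j}\|^2=e^{-\operatorname{dist}(I,\xi_j)}$. With Proposition \ref{fixed}(c) this gives $\|Q_IE_j'\|\,\|Q_Ie_{\xi_j}\|\le\sqrt\omega$; for $I$ beyond $4t$ the second factor alone suffices. Therefore
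$$
\|Q_I(F_j\otimes F_j-e_{\xi_j}\otimes e_{\xi_j})Q_I\|\le2\|Q_IG_j\|\|Q_Ie_{\xi_j}\|+\|G_j\|^2\le C\sqrt{\delta_\sharp}.
$$
Lemma \ref{basic}(a) now yields part {\bf2}, and hence the inequality in \eqref{rateN}. \qed

\smallskip
The heights $c_j$ are distinct and the crests separate. So any other choice of positions for which the error tends to $0$ differs from the points $\xi_j$ by at most a constant times the sum of the two errors. As $\eta$ is arbitrary, all such choices satisfy $\xi_j=c_jt+o(t)$.

\begin{lemma}\label{mod}
Fix such a choice and $j\le N$. There are $\eps>0$, $T_0$ and $C$ with the following property. Let $T\ge T_0$ and let $r>0$ be a $C^1$ function on $[T,\infty)$ with
$$
|\dot r|\le r\le\eps,\qquad[u-\varphi_{c_j}(\cdot-\xi_j),\mu]^2_{(\xi_j-1,\xi_j+1)}\le\eps r .
$$
Then there is a $C^1$ function $x$ on $[T,\infty)$ with $|x-\xi_j|\le r$ and $|\dot x-u(t,x)|\le Cr$.
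\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty(-1,1)$ be even and equal to $1$ on $[-\frac12,\frac12]$. By \eqref{sys}, the function
$$\mathcal F(t,a)=\int u_x(t,s)\,\chi\bigl((s-a)/r(t)\bigr)\,ds$$
is $C^1$. On $\{|s-\xi_j|\le2r\}$, the measure $\nu$ has mass $O(r)$, and $u_x=-c_j\operatorname{sgn}(s-\xi_j)$ up to an error $O(\sqrt\eps\,r)$ in $L^1$. Thus $\mathcal F(t,\xi_j)=O(\sqrt\eps\,r)$, and $\partial_a\mathcal F=-2c_j+O(\sqrt\eps)$ for $|a-\xi_j|\le r/2$. So $\mathcal F(t,\cdot)$ has a unique zero $x(t)$ in this range, and $|x-\xi_j|\le r/10$.

Every maximum point of $u(t)$ on $\{|s-c_jt|\le\eta t/2\}$ lies within $C\eps r$ of $\xi_j(t)$. As $u$ is continuous, $|\xi_j(t')-\xi_j(t)|\le r/10$ for $t'$ near $t$. The implicit function theorem therefore shows that $x$ is $C^1$.

Finally, the equation $u_{xt}+(uu_x)_x=u^2-P+\nu/2$ gives, at $a=x(t)$,
$$
\partial_t\mathcal F+u(a)\partial_a\mathcal F=\frac1r\int\bigl(u(s)-u(a)\bigr)u_x(s)\,\chi'\Bigl(\frac{s-a}r\Bigr)ds+O(r)=O(r).
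$$
This is the bound on $\dot x$.
\end{proof}

Taking a function $r$ that tends to $0$ slowly enough proves part {\bf1}.

For the last sentence of part {\bf4}, note that Lemma \ref{basic}(a),(d),(e) and \eqref{speed} give, for $x>0$,
$$
[u(t),\mu(t)]_{(x,\infty)}\le C\bigl(\tau(x/2-2t)+e^{-x/4}\bigr).
$$
If $\alpha>0$, the energy in $\{x>Mt\}$ thus decays at an arbitrarily large exponential rate when $M$ is large. On $(\theta t,Mt+1)$ the two norms differ by a factor $O(\sqrt t)$. So they have the same rate.

\subsection{Optimality of the rates}
We first show that a wave ahead of a crest cannot disappear before it meets the crest. The next lemma does not use Hypothesis \ref{hyp}.

\begin{lemma}\label{approach}
Let $c>0$, $M\ge1$ and $2M\le D\le\infty$. Let $x\in C^1([T,\infty))$ satisfy $|\dot x-c|\le c/100$. For $t\ge T$ put $J(t)=x(t)+(M,2D)$, and assume that $|u(t)|\le c/100$ on $J(t)$ and $\|K_{J(t)}(t)\|\le c/100$. Then
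$$
\|K_{x(T)+(M,D)}(T)\|\le C\sup_{t\ge T}\|K_{x(t)+(M,4M)}(t)\| .
$$
\end{lemma}
\begin{proof}
Let $a(t,h)=\|K_{x(t)+(h,2h)}(t)\|$. By \eqref{IMS}, the left side is at most $C\sup_{M\le h\le D}a(T,h)$.

Let $2M\le h\le D$ and $a(t,h)>0$. By \eqref{IMS} again, $x(t)+(h,2h)$ contains a $\la$-interval of length at most $h/10$ with $a(t,h)\le(1+Ch^{-2})|\la|$. Transport it by \eqref{flow}. Relative to $x(\cdot)$, its endpoints have velocities in $[-1.03c,-0.97c]$. When its left endpoint reaches $x(t')+h/2$, its length is less than $h/2$. Hence $a(t,h)\le(1+Ch^{-2})a(t',h/2)$. Iterate until $h<2M$. The product of the factors is bounded by an absolute constant.
\end{proof}

In the rest of this subsection, $\xi_j(t)$ denote positions at which the error is at most $d(t)+e^{-3t}$.

\begin{lemma}\label{cross}
Let $j\le N$ and $0\le b<c_j$. There are $M$, $\eps$, $T_0$ and $C$ with the following property. Let $T\ge T_0$ and $r(t)=r_0e^{-bt}$, with $0<r(T)\le\eps$. Assume that
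$$
[u-\varphi_{c_j}(\cdot-\xi_j),\mu]^2_{(\xi_j-1,\xi_j+5M)}\le\eps r(t)\qquad(t\ge T).
$$
Then
$$\|K_{\xi_j(T)+(M+1,D-1)}(T)\|\le Cr(T)^{c_j/(c_j-b)},$$
where $D=\infty$ if $j=1$ and $D=\gamma T/4$ otherwise.
\end{lemma}
\begin{proof}
Write $c=c_j$ and let $x(\cdot)$ be given by Lemma \ref{mod}. By part {\bf1}, Lemma \ref{approach} applies if $M$ and $T_0$ are large and $\eps$ is small. As $r$ is non increasing and $T$ may be replaced by any later time, it suffices to bound $\delta=\|K_{x(T)+(M,4M)}(T)\|$. Note that $\delta\le C\eps$. If $\delta>0$, this interval is a $\la$-interval with $|\la|=\delta$, and we transport it.

Let $x(t)+p(t)$ be either endpoint. As long as $0<p\le4M+1$,
$$
\dot p=-c(1-e^{-p})+O\bigl(r+\delta+\sqrt{rp}\bigr).
$$
With $h=\log(e^p-1)$ and $q=(r+\delta)/p$, this reads $\dot h=-c+O(q+\sqrt q)$.

Fix a small $\eps_1$, take $\eps\ll\eps_1$, and define $T'>T$ by $(r(T')+\delta)e^{c(T'-T)}=\eps_1$. Suppose that $t\le T'$ and that $|h(t)-h(T)+c(t-T)|\le1$. Then $p\asymp e^{-c(t-T)}$ and $q\le C\eps_1e^{-(c-b)(T'-t)}$. The error in the equation for $h$ thus has integral $O(\sqrt{\eps_1})$. By continuity the bound on $h$ holds up to $T'$.

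At time $T'$ both endpoints satisfy $p\asymp(r+\delta)/\eps_1$. So the interval avoids $\xi_j$, and the peakon does not contribute to its operator. Lemma \ref{basic}(a) gives $\delta\le C\sqrt{(r+\delta)r}$, that is, $\delta\le Cr(T')$. The definition of $T'$ then yields $e^{-(c-b)(T'-T)}\le Cr(T)$. Hence $\delta\le Cr(T)e^{-b(T'-T)}\le Cr(T)^{c/(c-b)}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, part 3.}
The doubling condition implies that $\tau$ dominates a negative power of $x$, and that $\tau_p(ax)\le C\tau(x)$ for fixed $a,p$ and large $x$. So part {\bf2} gives the upper bound. For the lower bound, use Lemma \ref{basic}(e), \eqref{speed} and Lemma \ref{cross} with $j=1$, $b=0$. We obtain
$$
\tau(4T)\le Cs_1(T,2T-1)\le C\sup_{t\ge T}d(t)^2+Ce^{-\gamma T},
$$
where the last term accounts for the tails of the other peakons. \qed

\smallskip
Next we show that small waves are indeed carried forward by the large peakons.

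\begin{lemma}\label{carried}
Assume that $\alpha>0$ and that the tail is gradual. Let $0\le n\le N$ with $p:=2n+1/\alpha>0$. Let $\vartheta\ge\theta$ satisfy $c_{n+1}<\vartheta<c_n$, where $c_0:=2$. Then $\rate\bigl(s_{n+1}(t,\vartheta t)\bigr)\le\vartheta/p$.
\end{lemma}
\begin{proof}
\emph{Step 1. A sequence of scales.} Put $R_k=X_1(0,2^{-k})$ and $h_k=\min(1,R_k-R_{k-1})$. We claim that, along a sequence $k\to\infty$,
\begin{equation}\label{seq}
R_k=(1/\alpha+o(1))\,k\log2,\qquad h_k\ge e^{-o(k)} .
\end{equation}
Suppose first that $\supp y_0$ is unbounded above. Then $R_k\to\infty$, and $\limsup R_k/(k\log2)=1/\alpha$ by Lemma \ref{basic}(e). Take a sequence realizing this upper limit. Replace each $k$ by the largest $k'\le k$ with $h_{k'}\ge k'^{-2}$. Then $R_{k'}\ge R_k-2$, and \eqref{seq} follows.

Otherwise let $a=\max\supp y_0$. Then $\alpha=\infty$, and $0<s_1(0,a-h)=O(h^q)$ as $h\downarrow0$ for every $q$. So $R_k\to a$ and $a-R_k\ge e^{-o(k)}$. Thus $h_k$ cannot decay exponentially, which again gives \eqref{seq}.

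\emph{Step 2. The spectral measure at time $0$.} Let $\delta=2^{-k}$ and $Y=Mk$, where $M$ is large in terms of $\alpha$, $n$ and $\vartheta$. Let $\eta$ be small. Below, the constants in exponents do not depend on $\eta$, and $k$ is large.

Apply Proposition \ref{static} at time $0$, with $n=0$, $X=R_{k-1}$, scale $2\delta$ and $r=4\delta^2$. We obtain $\delta'\in[\kappa\delta,\delta]$ and $X'=X_1(0,\delta')\ge R_k$ such that
$$\|Q_{X'}\Psi_\la\|^2\le e^{Y-R_k+C\eta k}\quad\text{on }S=\{\delta'/10\le|\la|\le\delta e^{\eta k}\}.$$
Let $F$ be a unit eigenvector of $K_{X'}$ for an eigenvalue $\la_0=\pm\delta'$. By \eqref{rankone} and Lemma \ref{basic}(d), $\|(K-\la_0)F\|^2\le C\delta^2/h_k$. Hence
$$
\delta'=|\ip{KF}F|\le\frac{\delta'}{10}+\delta e^{\eta k}\|E(S)F\|^2+\frac{C\delta}{h_ke^{\eta k}} .
$$
So $\|E(S)F\|^2\ge e^{-2\eta k}$, and Lemma \ref{expand} gives $e^Y\sigma_{0,Y}(S)\ge e^{R_k-C\eta k}$.

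\emph{Step 3. The spectral measure at time $t$.} Fix $0<\eta'<1$ and define $t$ by $\vartheta t=(1-\eta')pk\log2$. Apply Lemma \ref{evol} at the times $0$ and $t$, with $R=X_1(0,\eta\delta'/10)$. This gives $e^Y\sigma_{t,Y}(S)\ge e^{R_k-C\eta k}$.

Suppose that $s_{n+1}(t,\vartheta t)\le\eta\delta'/10$. By Proposition \ref{fixed}(a), $\la_i(\vartheta t)=c_i+o(1)$ for $i\le n$. Lemmas \ref{expand} and \ref{product} then give
$$
1\ge\sigma_{t,\vartheta t}(S)\ge\delta^{-2n}e^{R_k-\vartheta t-C\eta k}\ge e^{(\eta'p\log2-C\eta)k}.
$$
This is false for $\eta\ll\eta'$. Hence $s_{n+1}(t,\vartheta t)\ge\eta\kappa2^{-k}/10$ along our sequence. It remains to let $\eta'\to0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, equality in part 4.}
Let $\Gamma_*=\rate(d)$. If $\alpha=0$, then $d(t)\ge C^{-1}s_1(t,2t)-e^{-3t}\ge C^{-1}\tau(4t+1)-e^{-3t}$, so $\Gamma_*=0=\Gamma$. Let $\alpha>0$. We compare $\Gamma_*$ with each of the numbers that define $\Gamma$.

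(i) By Lemma \ref{basic}(a), $s_{N+1}(t,\theta t)\le Cd(t)$. Lemma \ref{carried} gives $\Gamma_*\le\theta/(2N+1/\alpha)$. In particular $2\Gamma_*<c_N$.

(ii) If $N\ge2$, let $j$ be the first index at which $\gamma'=\min_{j<N}(c_j-c_{j+1})$ is attained. By \eqref{trace}, $u(\xi_j)\le c_j+\sum_{i<j}\sigma_{\xi_j}(\{c_i\})$. By Proposition \ref{fixed}(c), this last sum has rate larger than $\gamma'$. On the other hand $\sum_i\varphi_{c_i}(\xi_j-\xi_i)\ge c_j+e^{-\gamma't+o(t)}$. So $\Gamma_*\le\gamma'$.

(iii) Let $p=2N-2+1/\alpha$. We show that $2\Gamma_*\le c_N/(p+1)$. For $p=0$ this follows from (i). Otherwise take $0<b<2\Gamma_*$. By (ii), the tails of the other peakons near $\xi_N$ have rate at least $\Gamma_*$. So Lemma \ref{cross} applies with $j=N$ and $r=e^{-bt}$. Let $c_N<\vartheta<\vartheta_1:=c_N+\gamma/8$. Using \eqref{IMS} with two intervals, we get
$$
s_N(t,\vartheta t)\le Ce^{-tbc_N/(c_N-b)}+Cs_N(t,\vartheta_1t).
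$$
If $N=1$ the last term can be omitted, since $D=\infty$. If $N\ge2$ it has rate at least $\vartheta_1/p$, by \eqref{flat} with $\vartheta_1$ in place of $\theta$. By Lemma \ref{carried}, the left side has rate at most $\vartheta/p$. Hence $bc_N/(c_N-b)\le\vartheta/p$. Letting $\vartheta\downarrow c_N$ gives $b\le c_N/(p+1)$.

(iv) Suppose that $\Gamma_*>\Gamma$. By (i)--(iii), $\Gamma=\theta-c_{N+1}$, and all the other numbers in the minimum are strictly larger. In particular $c_{N+1}>0$ and $\gamma>\Gamma$. Take $\eta$ small in Subsection \ref{upper}, so that $\delta_*$ and $\sqrt{\delta_\sharp}$ have rate larger than $\Gamma$. By \eqref{trace} and \eqref{decomp}, the error at $x=\theta t$, for the positions constructed there, is
$$
\int_{S_{N+1}}\la\,d\sigma_{t,\theta t}+O\bigl(\delta_*+\sqrt{\delta_\sharp}\bigr).
$$
The integral equals $e^{-\Gamma t+o(t)}$ by \eqref{weights}, because $c_{N+1}\in\supp\sigma_{0,R}$ and $\la_i(\theta t)\to c_i$. Passing to the nearly optimal positions moves each of them by at most $e^{-\Gamma t+o(t)}$. This changes the error at $\theta t$ by at most $e^{-(\Gamma+c_N-\theta)t+o(t)}$. So $d(t)\ge e^{-\Gamma t+o(t)}$, a contradiction. \qed

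\subsection{The case of a single peakon}
\noindent{\bf Proof of Theorem \ref{one}.}
By Lemma \ref{basic}(a),
\begin{equation}\label{pert}
\|K_0-c\,e_0\otimes e_0\|\le C[u_0-\varphi_c]_\R<\theta/200
\end{equation}
if $\eta_0$ is small. So $K_0$ has a simple eigenvalue $c^*$ with $|c^*-c|\le C[u_0-\varphi_c]_\R$, and the rest of its spectrum lies in $[-\theta/200,\theta/200]$.

Theorem \ref{main}, with $\theta/2$ in place of $\theta$, shows that (a) implies (c). For $\theta<c^*$ it also gives \eqref{rate1} and the case of equality, since $\theta-c_2>\theta/2$. As (c) contains (b), it remains to prove that (b) implies (a).

\emph{Step 1. The local energy converges.} Let $t_n\to\infty$. By \eqref{apriori} and Remark \ref{compact}, the solutions translated by $(t_n,x(t_n))$ converge along a subsequence to a solution $(\bar u,\bar\mu)$ of \eqref{sys}. By (b), $\bar u=\varphi_{c^*}(x-c^*t)$. Now $(\bar u,0)$ also solves \eqref{sys}. Subtracting the first equations shows that $e^{-|\cdot|}*\bar\mu$ does not depend on $x$. So $\bar\mu=k(t)\,dx$. Subtracting the second equations gives $\dot k=-2k\bar u_x$, which forces $k=0$. Hence, for every $M$,
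\begin{equation}\label{locconv}
[u(t)-\varphi_{c^*}(\cdot-x(t)),\mu(t)]_{x(t)+(-M,M)}\to0 .
\end{equation}

\emph{Step 2. The solution is small ahead of the crest.} Let $\eps=c/200$. By \eqref{pert}, at time $0$ there is no $(-\eps)$-interval and there are no two disjoint $\eps$-intervals. By \eqref{flow} this holds at all times. For large $t$, \eqref{locconv} gives $\|K_{x(t)+(-1,1)}\|>\eps$. Suppose that also $s_1(t,x(t)+1)>\eps$. Shrinking intervals and using Lemma \ref{basic}(b), we would find two disjoint bounded intervals with norm exactly $\eps$. This is impossible. So $s_1(t,x(t)+1)\le\eps$. By Lemma \ref{basic}(d), there is $M$ such that $|u|\le c/100$ on $(x(t)+M,\infty)$.

\emph{Step 3. Conclusion.} Lemma \ref{approach} now applies with $D=\infty$, at the speed $c^*$; to meet its constants, one replaces $200$ by $400$ above, since $c^*\ge c/2$. With \eqref{locconv} it gives $s_1(T,x(T)+M)\to0$ as $T\to\infty$. By \eqref{speed}, $\lim_{x\to\infty}s_1(T,x)$ does not depend on $T$. So this limit vanishes, and (a) follows from Lemma \ref{basic}(e). \qed

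\subsection{Trains of antipeakons and peakons}
\noindent{\bf Proof of Corollary \ref{line}.}
By Lemma \ref{basic}(a) and truncation of $u_0$, the operator $K_0$ is compact. The symmetry $u(t,x)\mapsto-u(t,-x)$ changes $K$ into an operator unitarily equivalent to $-K$. So Subsection \ref{upper} applies to every nonzero eigenvalue $c$. By \eqref{Gj}, its eigenvector satisfies $\|F_c-e_{x_c(t)}\|\to0$. The operator $K^\eps$ of the pair $(u-\sum_{|c|>\eps}\varphi_c(\cdot-x_c),\mu)$ is therefore $KE([-\eps,\eps])$ plus an operator of bounded rank that tends to $0$. Lemma \ref{basic}(a) gives the first assertion.

If $u_0\in H^1$, the Fourier transform gives for the Hilbert-Schmidt norm
$$
\sum c^2=\|K_0\|_{HS}^2=\tfrac14\ip{y_0}{e^{-|\cdot|}*y_0}=\tfrac12\|u_0\|_{H^1}^2 .
$$
Let $I$ run over the intervals $(k/2,k/2+1)$, $k\in\mathbb Z$. Then $\sum_IQ_I\le C$, so
$$\sum_I\|Q_IK^\eps Q_I\|^2\le C\|K^\eps\|_{HS}^2=C\sum_{|c|\le\eps}c^2+o(1).$$
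Lemma \ref{basic}(a) concludes the proof. \qed

\section{Appendix: Existence for data of infinite energy}
We check that every $u_0\in H^1_{ul}$ gives rise to a conservative solution. For $u_0\in H^1$, the solution of \cite{BC} comes with characteristics $\mathsf X(t,a)$, which we label by their initial position $a$. They are absolutely continuous in $a$ and satisfy
\begin{equation}\label{lag}
\mathsf X_t=u(t,\mathsf X),\quad \mathsf X_a=\zeta^2,\quad\partial_a\bigl(u(t,\mathsf X)\bigr)=2\zeta\zeta_t,\quad\nu(t)=\mathsf X(t,\cdot)_\#\bigl(4\zeta_t^2\,da\bigr),
\end{equation}
where
\begin{equation}\label{zeta}
\zeta_{tt}=\tfrac12(u^2-P)(t,\mathsf X)\,\zeta,\qquad\zeta(0,a)=1,\quad\zeta_t(0,a)=\tfrac12u_0'(a).
\end{equation}
In the variables $(v,q)$ of \cite{BC}, one has $\zeta=\sqrt{q(1+u_0'^2)}\cos(v/2)$.

Given $u_0\in H^1_{ul}$, take the solutions whose data are smooth cutoffs of $u_0$. They are uniformly bounded by \eqref{apriori}, and Remark \ref{compact} provides a limit $(u,\mu)$ with $\mu(0)=0$. By \eqref{zeta}, the corresponding quantities $|\zeta|+|\zeta_t|$ are locally bounded by $C(1+|u_0'|)$. So the characteristics converge locally uniformly along a subsequence. By dominated convergence, \eqref{lag} and \eqref{zeta} hold in the limit.

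The zeros of $\zeta(\cdot,a)$ are isolated. Hence, for a.e.\ $t$, we have $\zeta(t,a)\ne0$ for a.e.\ $a$. For such $t$, \eqref{lag} gives $u_x(t,\mathsf X)=2\zeta_t/\zeta$, and a change of variables gives $\nu(t)=u_x^2\,dx$. Thus $\mu(t)=0$ for a.e.\ $t$.

\end{document}
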